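\documentclass[11pt]{amsart}
\title{The Integral Bernstein Center of a Reductive $p$-adic Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\zz}{\mathfrak{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a $p$-adic field. Let $\ell\neq p$ be a prime dividing neither the order of the Weyl group of $G$ nor the order of the Galois action on its based root datum. We determine the center of the category of smooth $\bar{\Z}_\ell[G]$-modules: it is cut out of the classical Bernstein center by congruences involving only the formal degrees and characters of the discrete series of Levi subgroups. There is no restriction on $p$ or on the depth, and $\ell$ need not be banal. We deduce an extension of the presentation of Helm and Paige to all split simple adjoint groups. We also describe the whole center of a symplectic or split odd orthogonal group by Galois representations when $q$ has odd order modulo $\ell$.
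\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{S:Intro}

Let $F$ be a $p$-adic field with residue field $\F_q$ and let $G$ be the group of $F$-points of a connected reductive group. Fix a prime $\ell\neq p$, put $\Lambda=\bar{\Z}_\ell$, and identify $\bar{\Q}_\ell$ with $\C$. For a ring $R$, let $\zz_R(G)$ be the center of the category of smooth $R[G]$-modules. Bernstein \cite{BD} identified $\zz_\C(G)$ with the ring of regular functions on the variety of cuspidal supports. The subring $\zz_\Lambda(G)$, whose elements we call \emph{integral}, records how the components of that variety are glued together by congruences modulo $\ell$.

For $\GL_n(F)$ this subring was studied by Helm \cite{Helm}, and Paige \cite{Paige} made it explicit in the first interesting case. If $q$ has order $n\geq2$ modulo $\ell$ and $r=\ord_\ell(q^n-1)$, their results present the center of the principal block as
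\begin{equation}\label{E:HP}
E[T_1,\ldots,T_{n-1},T_n^{\pm1}]/\langle T_1,\ldots,T_{n-1}\rangle\cdot I_0,\qquad E=\big(\Lambda[X]/(X^{\ell^r}-1)\big)^{X\mapsto X^q},
\end{equation}
where $I_0$ is the kernel of $X\mapsto1$. Paige's calculation supported a conjecture of Helm which has since been proved.

\begin{thm*}[Helm and Moss \cite{HM}]
The local Langlands correspondence identifies $\zz_\Lambda(\GL_n(F))$ with the ring $R_n$ of invariant functions on the moduli space over $\Lambda$ of $n$-dimensional representations of the Weil group of $F$.
\end{thm*}

For general $G$, Dat, Helm, Kurinczuk and Moss have shown that $\zz_\Lambda(G)$ is finitely generated in each depth \cite{DHKM1}. They have also computed it when $\ell$ is banal \cite{DHKM2}, in which case no gluing takes place. Fargues and Scholze \cite{FS} map the functions on Langlands parameters to $\zz_\Lambda(G)$, but the image is in general a proper subring, since it cannot separate the members of an $L$-packet. For tame groups, Dat and Fintzen \cite{DF} reduce the problem to depth zero. The finite group calculation of Paige was generalized by Li and Shotton \cite{LS}. We know of no description of the whole ring at non-banal primes outside type $A$.

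In this paper we give such a description for every $G$. Let $W$ be the absolute Weyl group, and let $\Gamma$ be the finite group through which the Galois group of $F$ acts on the based root datum. We assume that $\ell$ does not divide $|W||\Gamma|$. For $\GL_n$ this is Paige's assumption $\ell>n$.

For a Levi subgroup $M$, let $M^1$ be the subgroup generated by its compact subgroups. Let $A_M$ be the lattice of values, at a fixed uniformizer, of the cocharacters of the split center of $M$, and put $\bar M=M/A_M$. An element $z\in\zz_\C(G)$ restricts to an element $z_M\in\zz_\C(M)$. As $\chi$ runs over the unramified characters of $M$, we expand
$$z_M(\pi\otimes\chi)=\sum_{\lambda\in M/M^1}z_{M,\lambda}(\pi)\chi(\lambda).$$
We call $z$ \emph{finite} if it is supported on finitely many Bernstein components. The decomposition by depth is defined over $\Z[1/p]$ (see Appendix A of \cite{Dat}), so it is enough to treat finite elements. For such $z$ we put
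\begin{equation}\label{E:Theta}
\Theta_{z,M,\lambda}=\sum_\pi d(\pi)\,z_{M,\lambda}(\pi)\,\Theta_\pi .
\end{equation}
Here $\pi$ runs over the discrete series of $\bar M$, $\Theta_\pi$ is its character, and $d(\pi)$ is its formal degree for a Haar measure giving volume $1$ to an open pro-$p$ subgroup. The sum is finite. Our main result is as follows (see Theorem \ref{Main}).

\begin{thm*}
Suppose that $\ell\nmid p|W||\Gamma|$. A finite element $z\in\zz_\C(G)$ is integral if and only if the following holds for every Levi subgroup $M$, every $\lambda\in M/M^1$, and every elliptic $s\in M$ of $\ell$-power order (including $s=1$). On the $\ell$-regular, regular elliptic elements $u$ of $Z_M(s)/A_M$, the function
$$u\mapsto\Theta_{z,M,\lambda}(su)$$
agrees with a $\Lambda$-linear combination of irreducible characters of $Z_M(s)/A_M$.
\end{thm*}

The integral center is thus determined by complex harmonic analysis, and all of the gluing takes place along the discrete series of Levi subgroups. In Section \ref{S:Helm} we solve the congruences in three situations.
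\begin{enumerate}
\item For $G$ split and $p$ good, an element supported on the unipotent components is integral exactly when every $d(\pi)z_{M,\lambda}(\pi)$ lies in $\Lambda$ (Theorem \ref{Unip}).
\item If moreover $G$ is simple adjoint and the order of $q$ is the Coxeter number, the center of the unipotent $\ell$-blocks is a fiber product built from Paige's ring $E$ (Theorem \ref{Coxeter}).
\item For $G=\mathrm{Sp}_{2n}(F)$ or $\mathrm{SO}_{2n+1}(F)$ and $q$ of odd order, the whole of $\zz_\Lambda(G)$ is a product of explicit subrings of the rings $R_k$ (Theorem \ref{Linear}).
\end{enumerate}

Our results fall short of a full generalization of the theorem of Helm and Moss in two respects. We exclude the primes dividing $|W||\Gamma|$. Also, the general answer is given by characters rather than parameters, so we do not prove the conjecture of \cite{DHKM2} on local Langlands in families.

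The model for the main theorem is Brauer's description of the integral class functions on a finite group, one $\ell$-section at a time. We view central elements as distributions through the Plancherel formula, as in \cite{MT}. Section \ref{S:Cusp} combines the combinatorial lemma of \cite{BDK} with integral second adjointness to reduce to cuspidal test functions. Section \ref{S:Sections} shows that this reduction is compatible with the distinction between $\ell$-regular and $\ell$-singular elements, which is the main difficulty. Section \ref{S:Main} concludes using the elliptic theory of Kazhdan, Arthur, and Schneider and Stuhler. For related work on the cocenter modulo $\ell$, see \cite{He}.

\section{A Reduction to Cuspidal Functions}\label{S:Cusp}

From now on $\ell\nmid p|W||\Gamma|$. The condition on $\Gamma$ will not be used before Lemma \ref{Cent}. In this section $H$ is either $G$ or $\bar G$, and subgroups of $G$ and their images in $H$ are denoted by the same letters.

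Unless otherwise stated, Haar measures give open pro-$p$ subgroups volume in $p^{\Z}$. Let $\HH(H,\Lambda)$ be the convolution algebra of locally constant compactly supported $\Lambda$-valued functions. We write $e_J$ for the idempotent of an open pro-$p$ subgroup $J$ and $\delta_g$ for the point mass at $g$. The center of the category is the endomorphism ring of the bimodule $\HH(G,\Lambda)$. Hence $z\in\zz_\C(G)$ is integral if and only if it preserves $\HH(G,\Lambda)$. Since $z$ commutes with translations, this says that
\begin{equation}\label{E:Int}
(zf)(1)\in\Lambda\quad\text{for all }f\in\HH(G,\Lambda).
\end{equation}

For regular semisimple $\gamma$, let $O_\gamma(f)$ be the orbital integral over $T\backslash H$, where $T$ is the maximal torus containing $\gamma$. If $T$ is compact we give it volume $1$, so that $O_\gamma(f)=\int_Hf(x^{-1}\gamma x)\,dx$. In all cases $O_\gamma$ maps $\HH(H,\Lambda)$ to $\Lambda$.

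We use two results of Kazhdan \cite{Kaz}. Two functions have the same trace on every irreducible representation if and only if they have the same regular orbital integrals. We then call them \emph{equivalent}; by the Plancherel formula they have the same value at $1$. A function has trace zero on every properly parabolically induced representation if and only if its orbital integrals vanish at the regular non-elliptic elements. We then call it \emph{cuspidal}. These results pass from $G$ to $\bar G$ by considering one coset of $G^1$ at a time.

Let $P=MN$ be a parabolic subgroup. Since $\sqrt q\in\Lambda^\times$, normalized induction $i_P$ and the normalized Jacquet functor $r_P$ are defined over $\Lambda$. Suppose that $f\in\HH(H,\Lambda)$ is invariant under conjugation by an open pro-$p$ subgroup $J$. The usual formula for an induced character reads $\tr(i_P\sigma)(f)=\tr\sigma(f_P)$, where
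\begin{equation}\label{E:Const}
f_P(m)=\sum_{x\in P\backslash H/J}\frac{\vol(J)}{\vol(P\cap xJx^{-1})}\,\delta_P^{1/2}(m)\int_Nf(x^{-1}mnx)\,dn .
\end{equation}
In particular $f_P\in\HH(M,\Lambda)$.

We need the corresponding statement for $r_P$. It rests on second adjointness (Corollary 1.3 of \cite{DHKM1}): over any $\Z[1/p]$-algebra, the Jacquet functor is, up to a twist, right adjoint to induction from the opposite parabolic $M\bar N$. The next lemma is a form of Bernstein's stabilization theorem.

\begin{lem}\label{Ordinary}
Let $J=J_{\bar N}J_MJ_N$ be an open pro-$p$ subgroup with an Iwahori decomposition. There is an idempotent $\varepsilon\in e_J\HH(H,\Lambda)e_J$ such that $\varepsilon V\to(r_PV)^{J_M}$ is bijective for every smooth $\Lambda[H]$-module $V$. It commutes with $\delta_m$ for every $m\in M$ normalizing $J$.
\end{lem}

\begin{proof}
Choose $a$ in the center of $M$ that strictly contracts $J_N$ and strictly expands $J_{\bar N}$, and put $U=e_J\delta_ae_J$. By Jacquet's lemma the projection induces an isomorphism $V^J[U^{-1}]\cong(V_N)^{J_M}$. Being a right adjoint, the Jacquet functor commutes with products. Hence for $B=e_J\HH(H,\Lambda)e_J$, on which $U$ acts from the left, the map
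$$\Big(\prod_{n\geq0}B\Big)[U^{-1}]\to\prod_{n\geq0}\big(B[U^{-1}]\big)$$
is bijective. Its injectivity shows that one power $U^m$ kills the kernel of $B\to B[U^{-1}]$. Its surjectivity, applied to $(U^{-n}\cdot1)_n$, shows that $B\to B[U^{-1}]$ is onto.

It follows that $B=\ker U^m\oplus U^mB$ as right $B$-modules, with $U$ bijective on the second summand. The projection onto that summand is left multiplication by an idempotent $\varepsilon$, which commutes with everything that commutes with $U$. Finally, $U\varepsilon$ is a unit of $\varepsilon B\varepsilon$ and $U^m(e_J-\varepsilon)=0$, so $\varepsilon V=V^J[U^{-1}]$ for every $V$.
\end{proof}

Given $h\in\HH(M,\Lambda)$, choose $J$ so small that $h$ is bi-invariant under $J_M$. Then $h$ is an endomorphism of the functor $V\mapsto\varepsilon V$, and so is given by an element $h^H\in\varepsilon\HH(H,\Lambda)\varepsilon$. It satisfies
\begin{equation}\label{E:Up}
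\tr\pi(h^H)=\tr(r_P\pi)(h)
\end{equation}
for every irreducible complex $\pi$, and this determines $h^H$ up to equivalence.

The following is the combinatorial lemma of Section 5 of \cite{BDK}. We recall its proof in order to see the denominators.

\begin{lem}\label{Projector}
Let $\mathsf T_P=i_Pr_P$ act on the Grothendieck group of complex representations of finite length, with $|W|$ inverted. There are $c_P\in\Z[1/|W|]$, indexed by the proper standard parabolic subgroups, such that $\mathsf A=1+\sum_Pc_P\mathsf T_P$ kills every properly induced representation.
\end{lem}

\begin{proof}
In the Grothendieck group, induction $i_L$ from a Levi subgroup $L$ does not depend on the parabolic and is invariant under conjugation. For $L$ standard, the geometric lemma therefore writes $\mathsf T_Pi_L\sigma$ as a sum, over double cosets $w$, of the representations induced from the Jacquet modules of $\sigma$ at the standard Levi subgroups $L\cap w^{-1}Mw$. In particular, a product of operators $\mathsf T_P$ with $P$ proper is a sum of such operators.

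Let $\mathcal R^j$ be spanned by the representations induced from Levi subgroups whose split center has dimension at least $j$. Every $\mathsf T_P$ preserves $\mathcal R^j$. Suppose that $M$ and $L$ both have split center of dimension $j$, and put $w_P=|N_G(M)/M|$, a divisor of $|W|$. Modulo $\mathcal R^{j+1}$, the element $\mathsf T_Pi_L\sigma$ equals $w_Pi_L\sigma$ if $L$ is conjugate to $M$ and vanishes otherwise. We may thus take for $\mathsf A$ the product of the operators $1-w_P^{-1}\mathsf T_P$, applied in order of increasing $j$.
\end{proof}

For a function $f$ on $H$ we now put
$$f^{\mathrm c}=f+\sum_Pc_P(f_P)^H,\qquad\text{so that}\qquad\tr\pi(f^{\mathrm c})=\tr(\mathsf A\pi)(f).$$
The function $f^{\mathrm c}$ is cuspidal. It is $\Lambda$-valued if $f$ is, and it is equivalent to $f$ if $f$ is cuspidal.

\begin{pro}\label{Reduction}
A finite element $z\in\zz_\C(G)$ is integral if and only if, for all $M$ and $\lambda$, we have $\Theta_{z,M,\lambda}(f)\in\Lambda$ for every cuspidal $f\in\HH(\bar M,\Lambda)$.
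\end{pro}

\begin{proof}
We first show that, for a fixed $M$, the stated condition is equivalent to
\begin{equation}\label{E:CuspInt}
(z_Mf)(1)\in\Lambda\quad\text{for all cuspidal }f\in\HH(M,\Lambda).
\end{equation}
The restriction of a cuspidal function to a coset of $M^1$ is cuspidal, so in \eqref{E:CuspInt} we may suppose $f$ supported on one coset $\lambda^{-1}$. The element $z_{M,\mu}$ shifts supports by $\mu$. Thus $(z_Mf)(1)=(z_{M,\lambda}f)(1)$, and $z_{M,\lambda}f$ is a cuspidal function supported on $M^1$, which embeds in $\bar M$. The Plancherel formula for $\bar M$ gives $(z_Mf)(1)=\Theta_{z,M,\lambda}(f)$. Moreover, twisting by the characters of $\bar M/M^1$ in \eqref{E:Theta} shows that $\Theta_{z,M,\lambda}$ is supported on the image of the coset $\lambda^{-1}$. This proves the equivalence.

Suppose that $z$ is integral. It acts on $i_PV$ as $i_P(z_M)$, and it preserves $i_P\HH(M,\Lambda)$. Evaluating at $1$ shows that $z_M$ is integral, and \eqref{E:CuspInt} follows.

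Conversely, suppose that \eqref{E:CuspInt} holds for all $M$. By induction $z_M$ is integral for every proper $M$. Let $f\in\HH(G,\Lambda)$. By \eqref{E:Up}, $z\cdot(f_P)^G$ is equivalent to the $\Lambda$-valued function $(z_Mf_P)^G$. Hence
$$(zf)(1)=(zf^{\mathrm c})(1)-\sum_Pc_P\,(z_Mf_P)^G(1)\in\Lambda,$$
which is \eqref{E:Int}.
\end{proof}

\section{Orbital Integrals on $\ell$-Sections}\label{S:Sections}

We now take $H=\bar G$, a group with compact center. An element is \emph{compact} if it lies in a compact subgroup; every regular elliptic element is compact. A compact element is \emph{$\ell$-regular} if the closed subgroup it generates has pro-order prime to $\ell$, and \emph{$\ell$-singular} otherwise. We reserve both terms for compact elements. An \emph{$\ell$-element} is an element of finite $\ell$-power order.

Each compact element is uniquely a commuting product $su$ of an $\ell$-element $s$, its \emph{$\ell$-part}, and an $\ell$-regular element $u$. The \emph{section} of $s$ consists of the compact elements whose $\ell$-part is conjugate to $s$. The set of compact elements is open and closed. By Sylow's theorem the same is true of each section, and each compact open subgroup has finitely many classes of $\ell$-elements. As $H$ has finitely many classes of maximal compact subgroups, it has finitely many classes of $\ell$-elements. We fix $c$ such that they all have order dividing $\ell^c$.

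For a finite group, the next lemma is a form of Brauer's second main theorem. The proof by cyclic rotation is modeled on classical arguments about idempotents in infinite group rings (compare \cite{Bass}).

\begin{lem}\label{Green}
Let $t\in H$ be an $\ell$-element and let $e\in\HH(H,\Lambda)$ be an idempotent commuting with $\delta_t$. Then $O_\gamma(e\delta_t)=0$ for every compact regular semisimple $\gamma$ outside the section of $t$.
\end{lem}

\begin{proof}
Let $n$ be any power of $\ell$ and put $b=n\ell^c$. Define maps on $H^b$ by
$$\mu(x_1,\ldots,x_b)=x_1\cdots x_bt,\qquad\sigma(x_1,\ldots,x_b)=(x_2,\ldots,x_b,tx_1t^{-1}).$$
The order of $\sigma$ is a power of $\ell$ divisible by $b$. Let $\Delta$ be the distribution on $H^b$ given by
$$\Delta(f_1\otimes\cdots\otimes f_b)=O_\gamma(f_1\cdots f_b\,\delta_t).$$
It is $\Lambda$-valued on $\Lambda$-valued functions, and it is supported on the preimage under $\mu$ of the closed conjugacy class of $\gamma$. Since $O_\gamma$ is a trace, $\Delta$ is invariant under $\sigma$. The function $\varphi=e\otimes\cdots\otimes e$ is also invariant under $\sigma$, and $\Delta(\varphi)=O_\gamma(e\delta_t)$.

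We claim that $\sigma^n$ fixes no point of the support of $\Delta$. A fixed point is a sequence of period $n$ whose terms commute with $t$. Its image under $\mu$ is $y^{\ell^c}t$, where $y=x_1\cdots x_n$ commutes with $t$. If this image is compact, then so is $y$. Then $y^{\ell^c}$ is $\ell$-regular and the image lies in the section of $t$, so it is not conjugate to $\gamma$. This proves the claim.

The subgroups of $\langle\sigma\rangle$ are totally ordered, so the stabilizer of each point of the support lies in $\langle\sigma^n\rangle$. Each such point therefore has a $\sigma^n$-stable compact open neighborhood $Y$ for which $Y,\sigma Y,\ldots,\sigma^{n-1}Y$ are disjoint. Finitely many of the sets $\bigsqcup_i\sigma^iY$ cover the intersection of the supports of $\Delta$ and $\varphi$. Removing from each the union of its predecessors, we may take them to be disjoint. Then
$$\Delta(\varphi)=n\sum_Y\Delta(\varphi1_Y)\in n\Lambda .$$
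As $n$ is an arbitrary power of $\ell$, this number is zero.
\end{proof}

\begin{pro}\label{Local}
If $f\in\HH(H,\C)$ is supported on $\ell$-singular elements, then $O_\gamma(f^{\mathrm c})=0$ for every $\ell$-regular, regular semisimple $\gamma$.
\end{pro}

\begin{proof}
It suffices to treat each $(f_P)^H$. As $N$ has no $\ell$-torsion, if $mn$ is $\ell$-singular then so is $m$. By \eqref{E:Const}, $f_P$ is therefore a sum of functions $h$, each supported on the $\ell$-singular elements of some compact open subgroup $K$ of $M$.

The group $K$ fixes a point of the building of $G$ that lies in the building of $M$. A deep Moy--Prasad subgroup at that point gives a $J$ as in Lemma \ref{Ordinary} which is normalized by $K$, with $J_M\subset K$ and $h$ bi-invariant under $J_M$. We view $h$ as an element of the group algebra of the finite group $\mathsf K=K/J_M=KJ/J$. Then $h^H=\varepsilon h$, and $\varepsilon$ commutes with this group algebra.

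For any finite group, the characters of the projective modules over $\Lambda$ span the class functions supported on $\ell$-regular elements (Section 18.3 of \cite{Serre}). Equivalently, each $\ell$-regular element is, modulo commutators, a $\C$-linear combination of idempotents of the group ring over $\Lambda$. We apply this to the centralizers in $\mathsf K$. It follows that, modulo commutators, $h$ is a linear combination of elements $et$, where $t\neq1$ is an $\ell$-element of $\mathsf K$ and $e\in\Lambda[Z_{\mathsf K}(t)]$ is an idempotent. Lift $t$ to an $\ell$-element of $K$. Then $\varepsilon e$ is an idempotent of $\HH(H,\Lambda)$ commuting with $\delta_t$, and Lemma \ref{Green} applies.
\end{proof}

We next compare a section with the $\ell$-regular part of a centralizer.

\begin{lem}\label{Cent}
Every $\ell$-element $s$ of $\bar G$ lies in $G^1$. Its centralizer $L$ in $G$ is the group of points of a connected reductive group, and its centralizer in $\bar G$ is $L/A_G$.
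\end{lem}

\begin{proof}
Let $Z^\circ$ be the connected center of $G$ and $S$ its maximal split subtorus. The order of $\bar G/G^1$ divides that of the cokernel of $X^*(G)^\Gamma\to X^*(S)$. The order of the center of the derived group divides $|W|$, so $X^*(G)\otimes\Z_\ell=X^*(Z^\circ)\otimes\Z_\ell$. Since $\ell\nmid|\Gamma|$, the invariants of this module map isomorphically onto its coinvariants, which form $X^*(S)\otimes\Z_\ell$. Hence $\bar G/G^1$ has order prime to $\ell$, and $s\in G^1$.

The component group of the centralizer of $s$ is a subquotient of $W$ whose exponent divides the order of $s$ (see \cite{Steinberg}), so it is trivial. The last statement holds because commutators lie in $G^1$ and $A_G\cap G^1=1$.
\end{proof}

We call $s$ \emph{elliptic} if $L$ and $G$ have the same split center, so that $L/A_G=\bar L$. The $\ell$-part of a regular elliptic element is elliptic.

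Fix an elliptic $\ell$-element $s$, and let $f$ be invariant under conjugation by a compact open subgroup $K$ of $H$. Put $K_x=\bar L\cap xKx^{-1}$. We define $f_s$ on $\bar L$ to be zero off the $\ell$-regular elements, and by
\begin{equation}\label{E:Descent}
f_s(u)=\sum_{x\in\bar L\backslash H/K}\frac{\vol(K)}{\vol(K_x)}f(x^{-1}sux)
\end{equation}
for $\ell$-regular $u$. Only finitely many $x$ contribute. Indeed, the compact elements of the support of $f$ lie in finitely many compact open subgroups, each with finitely many classes of $\ell$-elements. If $f$ is $\Lambda$-valued and $K$ is pro-$p$, then $f_s$ is $\Lambda$-valued.

\begin{lem}\label{Descent}
An $\ell$-regular $u\in\bar L$ is regular semisimple in $L$ if and only if $su$ is so in $G$, and then $O_u(f_s)=O_{su}(f)$. In particular, $f_s$ is cuspidal if $f$ is. For a locally integrable class function $\Theta$, the integral of $f\Theta$ over the section of $s$ is $\int_{\bar L}f_s(u)\Theta(su)\,du$.
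\end{lem}

\begin{proof}
Each eigenvalue of $\Ad(su)$ on $\operatorname{Lie}G/\operatorname{Lie}L$ is the product of a nontrivial $\ell$-power root of unity and a unit whose residue has order prime to $\ell$. Thus $\det(1-\Ad(su))$ on this space is a unit. This gives the statement on regularity. It also shows that $(x,u)\mapsto x^{-1}sux$, which parametrizes the section modulo the action of $\bar L$, has Jacobian of absolute value $1$. Both formulas now follow by splitting the integral over $x$ into double cosets $\bar LxK$.
\end{proof}

\section{The Central Action on the Discrete Series}\label{S:Main}

We keep $H=\bar G$. By a \emph{virtual character} we mean a finite $\C$-linear combination of irreducible characters of $H$. In view of Proposition \ref{Reduction}, we must decide when a virtual character is $\Lambda$-valued on the cuspidal elements of $\HH(H,\Lambda)$.

\begin{defn}
A virtual character $\Theta$ of $H$ satisfies \emph{Brauer's condition} if, for every elliptic $\ell$-element $s$ with centralizer $L$, there is a $\Lambda$-linear combination $\Phi_s$ of irreducible characters of $\bar L$ such that $\Theta(su)=\Phi_s(u)$ for all $\ell$-regular, regular elliptic $u\in\bar L$.
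\end{defn}

We need three facts about complex characters. Let $\langle\ ,\ \rangle$ be the elliptic inner product. Discrete series characters are orthonormal for it.

\begin{lem}\label{Compact}
If $f\in\HH(H,\Lambda)$ is cuspidal, then $\tr\pi(f)\in\Lambda$ for every irreducible $\pi$.
\end{lem}

\begin{proof}
The function $f$ is equivalent to its restriction to the compact elements. That restriction is a $\Lambda$-linear combination of functions $\delta_ge_J$, with $g$ compact and normalizing the open pro-$p$ subgroup $J$. The trace of such a function is $\tr(g\,|\,\pi^J)$, a sum of roots of unity.
\end{proof}

\begin{lem}\label{Arthur}
Suppose that $f\in\HH(H,\C)$ is cuspidal and that $\tr\pi(f)\in\Lambda$ for every irreducible $\pi$. Then on the regular elliptic set, $\gamma\mapsto O_\gamma(f)$ is a $\Lambda$-linear combination of irreducible characters.
\end{lem}

\begin{proof}
We use Theorem 5.1 and Corollary 6.2 of \cite{Arthur}. Arthur attaches a virtual character $\Theta_\tau$ to each elliptic triple $\tau=(M,\sigma,w)$, where $w$ lies in a central extension of the $R$-group of $\sigma$. It is a combination of tempered characters with algebraic integer coefficients. Taken up to scalars, the $\Theta_\tau$ are orthogonal, and
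$$O_\gamma(f)=\sum_\tau\frac{\Theta_\tau(f)}{\langle\Theta_\tau,\Theta_\tau\rangle}\,\overline{\Theta_\tau(\gamma)},$$
the sum being finite. The denominator is the order of a subgroup of the $R$-group times $|\det(1-w)|$, the determinant being taken on $\mathfrak a_M/\mathfrak a_G$. Since the $R$-group is a subquotient of $W$, this is an integer whose prime factors divide $|W|$. It is therefore a unit in $\Lambda$.
\end{proof}

The third fact is the character formula of Schneider and Stuhler (Section III.4 of \cite{SS}). For a facet $\mathfrak f$ of the reduced building, let $H_{\mathfrak f}$ be its stabilizer, which is compact, and let $\epsilon_{\mathfrak f}$ be the orientation character. Let $U_{\mathfrak f}=U_{\mathfrak f}^{(e)}$ be the open normal pro-$p$ subgroup of level $e\geq0$. Given $\Psi=\sum b_i\Theta_{\pi_i}$, choose $e$ so that each $\pi_i$ is spanned by the subspaces $\pi_i^{U_{\mathfrak f}}$. Put $\theta_{\mathfrak f}(g)=\sum b_i\tr(g\,|\,\pi_i^{U_{\mathfrak f}})$ for $g\in H_{\mathfrak f}$, and
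\begin{equation}\label{E:EP}
f_\Psi=\sum_{\mathfrak f\bmod H}(-1)^{\dim\mathfrak f}\,\frac{\epsilon_{\mathfrak f}\theta_{\mathfrak f}}{\vol(H_{\mathfrak f})} .
\end{equation}

\begin{lem}\label{EP}
The function $f_\Psi$ is cuspidal, and $O_\gamma(f_\Psi)=\Psi(\gamma)$ for regular elliptic $\gamma$.
\end{lem}

\begin{proof}
We recall the argument, since $H$ need not be algebraic. We may take $\Psi=\Theta_\pi$. By Theorem 2.4 of \cite{MS}, for every convex subcomplex $\Sigma$ of the building, the chain complex of $\Sigma$ with coefficients $\pi^{U_{\mathfrak f}}$ resolves $\pi_\Sigma=\sum_{\mathfrak f\subset\Sigma}\pi^{U_{\mathfrak f}}$.

Taking the whole building gives $\tr\rho(f_\Psi)=\sum(-1)^i\dim\operatorname{Ext}^i_H(\pi,\rho^\vee)$. If $\rho$ is properly induced, this integer is constant when the inducing representation moves in a connected family of unramified twists. It vanishes for a generic twist, so $f_\Psi$ is cuspidal.

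Now let $\gamma$ be regular elliptic and let $J$ be a small open subgroup normalized by $\gamma$. Take $\Sigma$ finite and stable under $\gamma J$. Take it so large that $\pi^J\subset\pi_\Sigma$ and that it contains the finitely many facets stable under an element of $\gamma J$. The Hopf trace formula gives $O_g(f_\Psi)=\tr(g\,|\,\pi_\Sigma)$ for $g\in\gamma J$. Averaging over $\gamma J$ gives $O_\gamma(f_\Psi)=\tr(\gamma\,|\,\pi^J)=\Theta_\pi(\gamma)$.
\end{proof}

By the Weyl integration formula it follows that, for irreducible $\pi$,
\begin{equation}\label{E:Pairing}
\langle\Psi,\Theta_\pi\rangle=\tr\pi^\vee(f_\Psi)=\sum_{\mathfrak f\bmod H}(-1)^{\dim\mathfrak f}\langle\epsilon_{\mathfrak f}\theta_{\mathfrak f},\pi^{U_{\mathfrak f}}\rangle_{H_{\mathfrak f}} .
\end{equation}
In particular, the elliptic inner product of two irreducible characters is an integer.

\begin{pro}\label{Lattice}
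A virtual character $\Theta$ of $H$ is $\Lambda$-valued on the cuspidal elements of $\HH(H,\Lambda)$ if and only if it satisfies Brauer's condition. In that case the functions $\theta_{\mathfrak f}$ attached to $\Psi=\mathsf A\Theta$ are $\Lambda$-valued.
\end{pro}

\begin{proof}
Suppose that Brauer's condition holds, and let $f\in\HH(H,\Lambda)$ be cuspidal. Only the regular elliptic elements contribute to $\Theta(f)$. Form each $f_s$ using a pro-$p$ subgroup, so that it is cuspidal and $\Lambda$-valued. By Lemma \ref{Descent},
$$\Theta(f)=\sum_s\int_{\bar L}f_s(u)\Theta(su)\,du=\sum_s\Phi_s(f_s),$$
where $s$ runs over the classes of elliptic $\ell$-elements. This lies in $\Lambda$ by Lemma \ref{Compact}.

Conversely, suppose that $\Theta$ is $\Lambda$-valued on the cuspidal elements of $\HH(H,\Lambda)$. Then $\Psi(f)=\Theta(f^{\mathrm c})\in\Lambda$ for every $f\in\HH(H,\Lambda)$. In particular $\theta_{\mathfrak f}(g)=\Psi(\delta_ge_{U_{\mathfrak f}})\in\Lambda$. Properly induced characters vanish on the regular elliptic set, so $\Psi=\Theta$ there.

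Fix an elliptic $\ell$-element $s$, and apply \eqref{E:Descent} to each term of \eqref{E:EP} with $K=H_{\mathfrak f}$. Note that $x^{-1}sux$ lies in $K$ if and only if both $s$ and $u$ lie in $K_x$. The result is a finite sum
$$\varphi_0=\sum_j\frac{\theta_j}{\vol(K_j)},$$
where $K_j$ is a compact open subgroup of $\bar L$ and $\theta_j$ is a locally constant $\Lambda$-valued class function on $K_j$, supported on $\ell$-regular elements. By Lemmas \ref{Descent} and \ref{EP}, $\varphi_0$ is cuspidal, and $O_u(\varphi_0)=\Theta(su)$ for all $\ell$-regular, regular elliptic $u$.

Each $\theta_j$ factors through the quotient of $K_j$ by an open normal pro-$p$ subgroup. For a finite group, the Brauer character table is invertible over $\Lambda$ and the decomposition map is surjective (Sections 16.1 and 18.2 of \cite{Serre}). Hence there is a $\Lambda$-linear combination $\chi_j$ of irreducible characters of $K_j$ that agrees with $\theta_j$ on the $\ell$-regular elements. Put
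$$\varphi=\sum_j\frac{\chi_j}{\vol(K_j)} .$$
Each trace of $\varphi$ is a $\Lambda$-linear combination of multiplicities of $K_j$-types, and so lies in $\Lambda$.

We now apply our results to the connected group $L$, whose Weyl group has order dividing $|W|$. The function $\varphi^{\mathrm c}$ is cuspidal and has traces in $\Lambda$. By Lemma \ref{Arthur}, its elliptic orbital integrals are given by a $\Lambda$-linear combination $\Phi_s$ of irreducible characters of $\bar L$. The difference $\varphi-\varphi_0$ is supported on $\ell$-singular elements, and $\varphi_0^{\mathrm c}$ is equivalent to $\varphi_0$. Thus for $\ell$-regular, regular elliptic $u$, Proposition \ref{Local} gives
$$\Phi_s(u)=O_u(\varphi^{\mathrm c})=O_u(\varphi_0^{\mathrm c})=O_u(\varphi_0)=\Theta(su).$$
This is Brauer's condition.
\end{proof}

Every Levi subgroup of $G$ inherits our assumption on $\ell$. Propositions \ref{Reduction} and \ref{Lattice} therefore combine to give the main result.

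\begin{thm}\label{Main}
Let $G$ be a connected reductive group over a $p$-adic field and suppose that $\ell\nmid p|W||\Gamma|$. A finite element $z\in\zz_\C(G)$ lies in $\zz_\Lambda(G)$ if and only if, for every Levi subgroup $M$ and every $\lambda\in M/M^1$, the virtual character
$$\Theta_{z,M,\lambda}=\sum_\pi d(\pi)\,z_{M,\lambda}(\pi)\,\Theta_\pi$$
of $\bar M$ satisfies Brauer's condition.
\end{thm}

\begin{rem}\label{R:Suff}
By Proposition \ref{Reduction} and Lemma \ref{Compact}, $z$ is integral whenever all of the numbers $d(\pi)z_{M,\lambda}(\pi)$ lie in $\Lambda$. Likewise, an element that vanishes on the discrete series of $G$ is integral as soon as its restrictions to proper Levi subgroups are. This explains the generators $T_1,\ldots,T_{n-1}$ of \eqref{E:HP}, and shows that they have analogues for every group.
\end{rem}

\section{Relation with the Results of Helm and Paige}\label{S:Helm}

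In this section we make Theorem \ref{Main} explicit in three cases. Recall that a depth zero representation $\pi$ is \emph{unipotent} if, for every facet $\mathfrak f$, the reductive quotient of the parahoric subgroup acts on $\pi^{U_{\mathfrak f}^{(0)}}$ through unipotent representations. This depends only on the Bernstein component of $\pi$, and it is compatible with passing to the cuspidal support. On the unipotent components, the sufficient condition of Remark \ref{R:Suff} is also necessary.

\begin{thm}\label{Unip}
Suppose that $G$ is split and that $p$ is good for $G$. An element $z\in\zz_\C(G)$ supported on the unipotent components is integral if and only if $d(\pi)z_{M,\lambda}(\pi)\in\Lambda$ for all $M$ and $\lambda$ and all discrete series $\pi$ of $\bar M$.
\end{thm}

\begin{proof}
Suppose that $z$ is integral. Put $H=\bar M$ and $\Psi=\mathsf A\Theta_{z,M,\lambda}$. Then $\Psi$ is a combination of unipotent representations, and $\langle\Psi,\Theta_\pi\rangle=d(\pi)z_{M,\lambda}(\pi)$. We use \eqref{E:Pairing} with $e=0$. It suffices to show that $\theta=\theta_{\mathfrak f}$ has inner product in $\Lambda$ with every character of $\mathsf N=H_{\mathfrak f}/U_{\mathfrak f}$. By Proposition \ref{Lattice}, $\theta$ is $\Lambda$-valued.

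The reductive quotient $\mathsf G$ of the parahoric subgroup is normal in $\mathsf N$. The quotient $\mathsf N/\mathsf G$ embeds in the fundamental group of the adjoint group of $M$, so its order is prime to $\ell$. For $x\in\mathsf N$, choose an extension $\tilde\rho$ to $\mathsf G\langle x\rangle$ of each $x$-stable unipotent character $\rho$ of $\mathsf G$. On the coset $\mathsf Gx$, the function $\theta$ is a $\C$-linear combination of the $\tilde\rho$. The inner product over this coset of $\tilde\rho$ with any character of $\mathsf N$ is an algebraic integer. It is therefore enough to show that the coefficients lie in $\Lambda$. This will follow if the $\tilde\rho$ are linearly independent on $\mathsf Gx$ modulo the maximal ideal of $\Lambda$.

Both $p$ and $\ell$ are good for $\mathsf G$, and $\ell$ does not divide the order of the component group of its center. By the main theorem of \cite{BDT}, the unipotent characters $\rho_i$ and the simple modules $S_i$ of the unipotent blocks can then be numbered so that the reduction of $\rho_i$ contains $S_i$ once and no $S_j$ with $j>i$. The bijection $\rho_i\mapsto S_i$ is the only one sending each character to one of its constituents, so it commutes with $x$.

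Thus on $\mathsf Gx$, the reductions of the $\tilde\rho_i$ are related by an invertible triangular matrix to the traces of extensions of the $x$-stable $S_i$. These traces are linearly independent on $\mathsf Gx$, because $\bar{\F}_\ell[\mathsf G]$ surjects onto $\prod_i\operatorname{End}(S_i)$.
\end{proof}

By \cite{FOS}, the formal degree of a unipotent discrete series is given by the formula of Hiraga, Ichino and Ikeda. The congruences of Theorem \ref{Unip} can therefore be read off from enhanced Langlands parameters and their adjoint $\gamma$-factors.

We turn to the analogue of \eqref{E:HP}. Let $G$ be split, simple and adjoint, with Coxeter number $h$, and suppose that $q$ has order $h$ modulo $\ell$. Then $\ell>h$, so $\ell\nmid|W|$. Let $K$ be a hyperspecial subgroup and let $\mathsf S$ be a Coxeter torus of its reductive quotient. The Sylow $\ell$-subgroup $D$ of $\mathsf S$ is cyclic of order $\ell^r$, where $r=\ord_\ell(q^h-1)$, and its nontrivial elements are regular. The normalizer of $\mathsf S$ acts on $D$ through the group of order $h$ generated by $s\mapsto s^q$. The invariants in $\Lambda[D]$ thus form the ring $E$ of \eqref{E:HP}. For $f\in E$ we write $f(1)$ for its image under $X\mapsto1$.

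Each nontrivial character $\chi$ of $D$ gives a cuspidal Deligne--Lusztig character $\rho_\chi=\pm R_{\mathsf S}(\chi)$ (see \cite{DL}), and so a supercuspidal representation $\pi_\chi$ compactly induced from $K$. Only the stabilizers of hyperspecial vertices have pro-order divisible by $\ell$, and they are all conjugate to $K$. By \cite{Lanard}, the depth zero representations whose Lusztig series have semisimple parameter of $\ell$-power order are cut out by an integral idempotent $e_1$. Here these are the unipotent representations and the $\pi_\chi$.

\begin{thm}\label{Coxeter}
In this situation, suppose that $p$ is good. An element $z\in e_1\zz_\C(G)$ is integral if and only if $z_M$ is integral for every proper $M$ and there is an $f\in E$ such that
$$z(\pi_\chi)=\chi(f)\qquad\text{and}\qquad d(\pi)\big(z(\pi)-f(1)\big)\in\Lambda$$
for every $\chi\neq1$ and every unipotent discrete series $\pi$ of $G$.
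\end{thm}

\begin{proof}
For $f\in E$, let $y_f\in\zz_\C(G)$ act on $\pi_\chi$ by $\chi(f)-f(1)$ and by zero on all other components. We claim that $y_f$ is integral. The formal degree of $\pi_\chi$ is $|D|^{-1}$ times a unit independent of $\chi$, and its character is the sum over $G/K$ of the conjugates of $\rho_\chi$. By \eqref{E:Int}, it suffices to see that $R_{\mathsf S}(\theta)$ is $\Lambda$-valued, where
$$\theta=|D|^{-1}\sum_\chi(\chi(f)-f(1))\chi .$$
By Fourier inversion $\theta$ is $\Lambda$-valued. By the character formula (Theorem 4.2 of \cite{DL}), each value of $R_{\mathsf S}(\theta)$ is an integer combination of values of $\theta$. This proves the claim.

Now suppose that $z(\pi_\chi)=\chi(f)$ for all $\chi\neq1$. Then $z-y_f-f(1)e_1$ is supported on the unipotent components, and it is integral exactly when $z$ is. Theorem \ref{Unip}, applied to $G$ and to its Levi subgroups, turns this into the stated conditions.

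It remains to find $f$ when $z$ is integral. Lift $s\in D\setminus\{1\}$ to an $\ell$-element of $K$. It is regular elliptic and fixes only one point of the building. By Lemma \ref{EP}, the character of a depth zero representation at $s$ is the trace of $s$ on the invariants under the pro-$p$ radical of $K$. For $\pi_\chi$ this is $\pm\sum_{i=0}^{h-1}\chi(s^{q^i})$. For a unipotent representation it does not depend on $s$.

By Theorem \ref{Main}, $\Theta_{z,G,1}(s)\in\Lambda$. Hence there is a constant $b$ such that
$$\phi(s)=b+|D|^{-1}\sum_{\chi\neq1}z(\pi_\chi)\chi(s)$$
lies in $\Lambda$ for all $s\neq1$. Each $z(\pi_\chi)$ lies in $\Lambda$, since $\pi_\chi$ has a stable lattice. Thus $\sum_{s\in D}\phi(s)=|D|b$ lies in $\Lambda$, and so does $\phi(1)$. We may take $f=\sum_s\phi(s^{-1})s$.
\end{proof}

Here $\ell$ is banal for the proper Levi subgroups, whose integral centers are thus the rings of invariants computed in \cite{DHKM2}. For $\mathrm{PGL}_n$ the unipotent discrete series are the unramified twists of the Steinberg representation, and we find the gluing expressed by \eqref{E:HP}. For other groups, non-generic representations are glued as well. For $G_2$, this applies to three of the four unipotent supercuspidal representations.

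Finally, we give a Galois description of the whole center in the manner of Helm and Moss. Let $G_n$ be either $\mathrm{Sp}_{2n}(F)$ or the split group $\mathrm{SO}_{2n+1}(F)$, with $p$ arbitrary. A cuspidal support for $G_n$ consists of a supercuspidal representation $\sigma$ of some $G_{n-k}$ and a cuspidal support for $\GL_k(F)$, the latter taken up to replacing any of its members by their duals. An element $z\in\zz_\C(G_n)$ is thus a family of elements $y_\sigma\in\zz_\C(\GL_k(F))$, each invariant under these replacements. Let $R_k^{\pm}\subset R_k$ be the subring of functions whose value at a semisimple complex representation $\rho$ depends only on $\rho\oplus\rho^\vee$. We use the unitary normalization of the local Langlands correspondence.

\begin{thm}\label{Linear}
Suppose that $\ell>\max(2,n)$ and that $q$ has odd order modulo $\ell$. Then $z\mapsto(y_\sigma)$ induces an isomorphism
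$$\zz_\Lambda(G_n)\cong\prod_{k=0}^n\ \prod_\sigma R_k^{\pm},$$
where $\sigma$ runs over the complex supercuspidal representations of $G_{n-k}$.
\end{thm}

\begin{proof}
By the theorem of Helm and Moss, we must show that $z$ is integral if and only if every $y_\sigma$ is.

We begin with an observation. Suppose that $y\in\zz_\Lambda(M'\times M'')$ and that $\tau$ is a supercuspidal representation of $M''$ whose central character takes values in $\Lambda^\times$. Then $\tau$ has a free stable lattice (II.4.12 of \cite{Vig}), and $y$ preserves the tensor product of this lattice with $\HH(M',\Lambda)$. Hence $y(\,\cdot\boxtimes\tau)$ lies in $\zz_\Lambda(M')$. Taking $M'\times M''=\GL_k(F)\times G_{n-k}$ shows that if $z$ is integral, so is every $y_\sigma$.

Next, $G_m$ has no nontrivial elliptic $\ell$-element. Indeed, let $\zeta\neq1$ be an eigenvalue of an $\ell$-element $s$. Since $-1$ is not a power of $q$ modulo $\ell$, $\zeta$ is not Galois conjugate to $\zeta^{-1}$. The eigenspaces for the conjugates of $\zeta$ and those for the conjugates of $\zeta^{-1}$ therefore span two rational isotropic subspaces in duality. These give a split torus in the center of the centralizer of $s$.

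Every regular elliptic element of $G_m$ is thus $\ell$-regular. Let $m\leq n$ and apply Theorem \ref{Main} to a depth projector of $G_m$. We find that $\sum d(\delta)\Theta_\delta$, summed over the discrete series of a given depth, agrees on the regular elliptic set with a $\Lambda$-linear combination of characters. By \eqref{E:Pairing}, $d(\delta)\in\Lambda$ for every discrete series $\delta$ of $G_m$.

Now suppose that every $y_\sigma$ is integral. To show that $z$ is integral, we may assume that only one $y=y_\sigma$ is nonzero and that it is finite. Write a Levi subgroup as $M=M'\times G_m$, with $M'$ a product of general linear groups. The discrete series of $\bar M$ on whose twists $z_M$ can be nonzero have the form $\pi'\boxtimes\delta$, where $\delta$ has cuspidal support $\tau_\delta\boxtimes\sigma$. Each factor of $\tau_\delta$ is a self-dual supercuspidal representation twisted by a half-integral power of $|\det|$ (see \cite{Xu}). By the observation, $y_\delta=y(\,\cdot\boxtimes\tau_\delta)$ lies in $\zz_\Lambda(M')$. We have
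$$\Theta_{z,M,\lambda}=\sum_\delta d(\delta)\,\Theta_{y_\delta,M',\lambda}\boxtimes\Theta_\delta .$$
Each $\Theta_{y_\delta,M',\lambda}$ satisfies Brauer's condition, each $d(\delta)$ lies in $\Lambda$, and the elliptic $\ell$-elements of $M$ lie in $M'$. Hence $\Theta_{z,M,\lambda}$ satisfies Brauer's condition, and Theorem \ref{Main} shows that $z$ is integral.
\end{proof}

When $q$ has even order, the groups $G_m$ can have nontrivial elliptic $\ell$-elements, and the factors for different $\sigma$ can be glued together. Theorem \ref{Main} still determines the center. To express the answer by parameters alone, one would need to compute from a Langlands parameter the restriction of a discrete series character to each $\ell$-section. We have not done this.

\end{document}
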